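# Entangled Gaussian states with a local model for all measurements

Claude

*Autonomous unpublished manuscript*

**Abstract.** Some entangled states of finite-dimensional systems violate no Bell inequality, whatever measurements are performed. For Gaussian states of light, local models have been available only for restricted families of measurements. We construct an open set of entangled two-mode Gaussian states that admit a local hidden state model, and hence a local hidden variable model, for all POVMs. More generally, there is a universal $\delta>0$ such that the one-mode Gaussian channel with gain $\tau$ and $N$ added photons makes all measurements jointly measurable when $N\ge\tau-\delta\min(\tau,1)$, although it breaks entanglement only when $N\ge\tau$. The main tool is a multiscale approximation theorem for entire functions.

## 1. Introduction

Entanglement is necessary for Bell nonlocality and for steering, but it is not sufficient. Werner [20] showed this for projective measurements, and Barrett [3] for positive operator-valued measures (POVMs).

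A bipartite state $\rho$ has a *local hidden state (LHS) model* [21] if there is one ensemble $(\sigma_\omega,\pi(d\omega))$ of states of the second party such that, for every POVM $M$ of the first party,
$$\operatorname{tr}_1[(M(\cdot)\otimes I)\rho]=\int P_M(\cdot|\omega)\,\sigma_\omega\,\pi(d\omega)\tag{1.1}$$
for some Markov kernel $P_M$. Such a state is called unsteerable, and it violates no Bell inequality.

A channel $\mathcal G$ is *incompatibility breaking* [6] if there is one *parent* POVM $G$ such that, for every POVM $M$,
$$\mathcal G^*(M(\cdot))=\int P_M(\cdot|\omega)\,G(d\omega).\tag{1.2}$$
In that case every state $(\mathcal G\otimes\mathrm{id})(\rho_0)$ satisfies (1.1), with ensemble $\operatorname{tr}_1[(G(d\omega)\otimes I)\rho_0]$. See [12] for this correspondence.

The basic entangled states of quantum optics are Gaussian, and the basic noise is the Gaussian channel $\mathcal G_{\tau,N}$ [19]. It sends the coherent state $|\beta\rangle$ to a thermal state with $N$ photons displaced by $\sqrt\tau\beta$, and it exists for $N\ge\tau-\min(\tau,1)$. The cases $\tau<1$, $\tau=1$ and $\tau>1$ are thermal loss, additive noise and amplification. It breaks entanglement exactly when $N\ge\tau$ [8]. We study the following question.

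> Is there an entangled Gaussian state that is local for all measurements?

The answer is known for restricted measurements.

- Steering and incompatibility breaking for Gaussian measurements are characterized in [21, 7]. For $\mathcal G_{\tau,N}$ the threshold is $N=\tau-\frac12$. Non-Gaussian measurements can steer beyond this threshold [22], and pure loss never breaks all incompatibility [15].
- Extendibility gives local models for a bounded number of settings [14, 4].
- Rahimi-Keshari et al. [16] and Jabbour and Brask [9] treat measurements whose Wigner functions become nonnegative after the available noise is moved onto them.

To our knowledge, no entangled Gaussian state has been shown to be local for all measurements, or even for all projective ones. We have three goals.

$(G_1)$ Find an entangled Gaussian state with an LHS model for all POVMs.

$(G_2)$ For every gain, find a Gaussian channel that breaks incompatibility but not entanglement.

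$(G_3)$ Show that such states lie all along the separability boundary of faithful two-mode Gaussian states.

The first candidate for a parent POVM is heterodyne detection. It fails as soon as entanglement survives.

**Example.** For additive noise,
$$\mathcal G_{1,N}^*(|1\rangle\langle1|)=\int\frac{e^{-|\alpha|^2/N}}{\pi N}\Big(1-\frac1N+\frac{|\alpha|^2}{N^2}\Big)|\alpha\rangle\langle\alpha|\,d\alpha ,$$
where $|1\rangle$ is the one-photon state. The density is negative near the origin for every $N<1$, so it is not a response function.

Finite-dimensional models usually hide a small entangled part behind separable noise. This is also unavailable: Shchukin and van Loock [17] show that a Gaussian channel with a nonzero entanglement-breaking part is itself entanglement breaking.

## 2. Main results

Theorem 6.3 achieves $(G_2)$. It gives a universal $\delta>0$ such that $\mathcal G_{\tau,N}$ is incompatibility breaking whenever
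$$N\ge\tau-\delta\min(\tau,1).\tag{2.1}$$
At every gain, this covers a fixed fraction of the noise interval in which entanglement survives. Corollary 6.4 applies these channels to a two-mode squeezed vacuum and gives $(G_1)$. Corollary 6.5 gives $(G_3)$. In comparison with [16, 9], nothing is assumed about the measurements. In comparison with [14, 4], their number is unrestricted.

The proof has three parts. A rank-one effect is described by an entire function $F$. It gives rise to a positive operator $K_F$, which is an average over complex displacements of $F$.

First, Theorem 4.4 approximates each displaced copy of $F$ by a vector from a short fixed list, in a norm adapted to $F$. The difficulty is that zeros at many scales can build up an unbounded quadratic term in $\log F$, as in Lindelöf's theory of functions of integer order [13]. We remove this term one scale at a time, using an exact symmetry.

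Second, Proposition 5.1 upgrades the approximation to an exact decomposition of $K_F$ over a fixed countable family of pure states, with stable weights.

Third, we average over phase space and redistribute the unused weight among the outcomes. The idea of redistribution is Barrett's [3]. Here it must be done locally and nonlinearly.

### 2.1. Organization

Section 3 collects preliminaries. Sections 4, 5 and 6 carry out the three parts, and Section 7 lists open questions. Lemmas 3.1, 4.3 and 6.1 are proved in the appendices.

### 2.2. Notation

- $\xi=(x,y)$ is a point of $\mathbb C^2$, and $[m]=(m,-\bar m)$ for $m\in\mathbb C$.
- $d\xi$ and $d\alpha$ denote Lebesgue measure on $\mathbb C^2$ and $\mathbb C$.
- $\zeta$ is a complex random variable with density $\pi^{-1}e^{-|\zeta|^2}$.
- $e_a(z)=e^{az}$ and $H^\sharp(z)=\overline{H(\bar z)}$.
- $uu^*$ is the rank-one operator $|u\rangle\langle u|$.
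- Outcome spaces of POVMs are standard Borel.

## 3. Preliminaries

### 3.1. Fock space

Let $\mathcal F_\Theta$ be the space of entire functions with squared norm $\frac\Theta\pi\int|u|^2e^{-\Theta|z|^2}$. Its reproducing kernel is $e^{\Theta z\bar z'}$. One mode is described by $\mathcal F=\mathcal F_1$, with number operator $\hat n$ and
$$D(\alpha)\varphi(z)=e^{\alpha z-|\alpha|^2/2}\varphi(z-\bar\alpha),\qquad|\alpha\rangle=D(\alpha)1 .$$
A bounded operator is determined by its expectations in coherent states. We use the standard formulas
$$\langle w|\mathcal G_{\tau,N}(|\beta\rangle\langle\beta|)|w\rangle=\frac1{1+N}\exp\Big(-\frac{|w-\sqrt\tau\beta|^2}{1+N}\Big),\tag{3.1}$$
$$q^{\hat n}=\int\varrho_q(\alpha)|\alpha\rangle\langle\alpha|\,d\alpha,\qquad\varrho_q(\alpha)=\frac{e^{-(1/q-1)|\alpha|^2}}{\pi q},\quad0<q<1.\tag{3.2}$$

### 3.2. A bilinear transform

Let $\mathcal S$ be the space of entire functions that are $O(e^{c|z|^2})$ for some $c<\frac1{10}$. Let $\mathcal E\subset\mathcal S$ consist of the functions of exponential type. For $f,H\in\mathcal S$ and $\varepsilon>0$, set
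$$\Phi_{f,H}(\xi)=\mathbb E\,f(x+\zeta)H(y+\bar\zeta),\qquad T^\varepsilon_{f,H}(\xi)=\Phi_{f,H}(\xi)\,e^{xy/2-(1+\varepsilon)|\xi|^2/4}.$$
Then $|T^\varepsilon_{f,H}|=|\Phi_{f,H}|e^{-W}$, where
$$W(\xi)=\tfrac14|x-\bar y|^2+\tfrac\varepsilon4|\xi|^2 .$$
For $|A|\le\frac1{100}$, let $\sigma=(1+|A|^2)^{1/2}$, let $Z$ be a real standard normal variable, and define
$$R_Af(z)=\sigma^{-1}\,\mathbb E\big[e^{-Aw^2/2}f(w)\big],\qquad w=\big(z+\sqrt{-\bar A}\,Z\big)/\sigma.\tag{3.3}$$
Parts (iii) and (iv) below are complexified forms of the usual Weyl and metaplectic covariance [5].

**Lemma 3.1.** *Let $f,H\in\mathcal S$.*

*(i) $f(x)H(y)=\mathbb E\,\Phi_{f,H}(x+\zeta,y-\bar\zeta)$.*

*(ii) $|T^\varepsilon_{f,H}([m])|\le\mathbb E|fH^\sharp|(\zeta)$ for every $m$.*

*(iii) Given $\xi_0=(x_0,y_0)$, put*
$$p=\tfrac12\big((1+\varepsilon)\bar x_0-y_0\big),\quad q=\tfrac12\big((1+\varepsilon)\bar y_0-x_0\big),\quad u=x_0+q,\quad v=y_0+p .$$
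*Let $f_1(z)=e^{-pz}f(z+u)$ and $H_1(z)=e^{-qz}H(z+v)$. Then*
$$T^\varepsilon_{f_1,H_1}(\xi)=\chi(\xi)\,T^\varepsilon_{f,H}(\xi+\xi_0),$$
*where $\chi$ does not depend on $f,H$ and has constant modulus $e^{\operatorname{Re}pq+W(\xi_0)}$.*

*(iv) If $R_Af$ and $R_{-\bar A}H$ belong to $\mathcal S$, then*
$$T^\varepsilon_{R_Af,R_{-\bar A}H}(\xi)=\sigma^{-1}T^\varepsilon_{f,H}(U_A\xi),$$
*where $U_A$ is the unitary map $(x,y)\mapsto\sigma^{-1}(x+\bar Ay,\ y-Ax)$.*

The proof is in Appendix A.

### 3.3. Division of entire functions

**Lemma 3.2.** *Let $g,h$ be entire and $M\ge0$. Suppose $|g|,|gh|\le e^M$ on $|z|\le2\rho$, and $\max_{|z|\le\rho}|g|\ge e^{-M}$. Then $|h|\le e^{18M}$ on $|z|\le\rho$.*

*Proof.* At points of the smaller disc, the Poisson kernel of the larger disc lies in $[\frac13,3]$. On $|z|=2\rho$, the function $M-\log|g|$ is nonnegative and dominates $\log|h|$. Since $\log|g|$ is subharmonic, the Poisson integral of this function is at most $2M$ at one point of the smaller disc. It is therefore at most $18M$ on all of that disc. Subharmonicity of $\log|h|$ finishes the proof. ∎

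## 4. Approximation from a finite list

We choose four absolute constants in this order: $\Lambda\ge180$ large, $\theta$ small, $\varepsilon$ small, and $n_0$ large. In this section and in Appendix B, $C$ denotes constants that depend on none of the four. Constants in $O(\cdot)$ may depend on $\Lambda$ and $\theta$ only. We write $T=T^\varepsilon$.

An entire function is *$r$-bounded* if its modulus is at most $e^{\Lambda\varepsilon(|z|^2+r^2)}$ everywhere. If $f,H$ are $r$-bounded, then, since $\Lambda\varepsilon\le\frac18$,
$$|\Phi_{f,H}(\xi)|\le2e^{2\Lambda\varepsilon(|\xi|^2+r^2)}.\tag{4.1}$$
For $\varepsilon R^2\ge n_0$, let $\mathcal C_R$ be the set of entire $f$ such that
$$|f(z)|\le e^{\varepsilon(|z|^2+R^2)}\ \text{ for all }z,\qquad\max_{|z|\le R}|f|\ge e^{-\varepsilon R^2}.$$

### 4.1. A priori bounds

The point of the next lemma is that $\Lambda$ does not appear in its conclusion.

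**Lemma 4.1.** *Let $n=\varepsilon r^2\ge n_0$. If $f,H$ are $r$-bounded and $|T_{f,H}|\le2$ on $|\xi|\le r$, then*
$$|fH^\sharp|(x)\le e^{\varepsilon|x|^2+\theta^2n}\qquad(|x|\le r/2).$$

*Proof.* Apply Lemma 3.1(i) with $y=\bar x$. The point $\xi=(x+\zeta,\bar x-\bar\zeta)$ satisfies
$$|\xi|^2=2|x|^2+2|\zeta|^2,\qquad W(\xi)=|\zeta|^2+\tfrac\varepsilon2(|x|^2+|\zeta|^2).$$
If $|\zeta|^2\le8\Lambda n$, then $|\xi|\le r$ and $|\Phi_{f,H}(\xi)|\le2e^{W(\xi)}$. This event contributes at most $16\Lambda n\,e^{\varepsilon|x|^2/2+4\Lambda\varepsilon n}$.

On the complementary event, (4.1) gives $|\Phi_{f,H}(\xi)|\le2e^{3\Lambda n+|\zeta|^2/2}$, which contributes at most $4e^{-\Lambda n}$. The claim follows once $8\Lambda\varepsilon\le\theta^2$ and $n_0$ is large. ∎

**Lemma 4.2.** *If $f\in\mathcal C_R$, $H\in\mathcal E$ and $\sup|T_{f,H}|\le1$, then $H$ is $R$-bounded.*

*Proof.* The function $H$ is $r$-bounded for some $r\ge R$. For $\rho\ge r$, Lemma 4.1 with radius $4\rho$ gives $|fH^\sharp|\le e^{5\varepsilon\rho^2}$ on $|z|\le2\rho$. By Lemma 3.2, $|H|\le e^{90\varepsilon\rho^2}$ on $|z|\le\rho$.

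Hence $|H(z)|\le e^{90\varepsilon(|z|^2+r^2)}$ everywhere, so $H$ is $\max(R,r/\sqrt2)$-bounded. Finitely many repetitions give the claim. ∎

### 4.2. Passing to a smaller scale

For $r$-bounded $f$, let $\mathcal H_r(f)$ be the set of $r$-bounded $H$ with $|T_{f,H}|\le2$ on $|\xi|\le r$.

**Lemma 4.3.** *Let $\varepsilon r^2\ge n_0$, $r'=\theta r$, $n'=\varepsilon r'^2$ and $m\in\mathbb C$. There is a list of $O(1)$ pairs $(m',L)$, with $m'\in\mathbb C$ and $L:\mathcal S\to\mathbb C[z]$ linear, which depends only on $(r,m)$. For every $r$-bounded $f$, one of the following holds.*

*(a) $|T_{f,H}([m])|\le e^{-n'}$ for all $H\in\mathcal H_r(f)$.*

*(b) There are an $r'$-bounded $f'$ and a pair $(m',L)$ in the list such that, for all $H\in\mathcal H_r(f)$, the function $LH$ is $r'$-bounded and*
$$\sup_{|\xi|\le r'}|T_{f',LH}|\le\sup_{|\xi|\le r}|T_{f,H}|+e^{-n'},\qquad\big|T_{f',LH}([m'])-T_{f,H}([m])\big|\le e^{-n'}.$$

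The proof is in Appendix B.

### 4.3. The finite list

**Theorem 4.4.** *Let $0<\eta<1$ and $\varepsilon R^2\ge n_0$. There is a set $\mathcal D_R$ of at most $C_\eta R^{O(1)}$ linear functionals on $\mathcal E$, where $C_\eta$ does not depend on $R$, with the following property. For every $f\in\mathcal C_R$, some $h\in\mathcal D_R$ satisfies*
$$|T_{f,H}(0)-h(H)|\le\eta\sup|T_{f,H}|\qquad(H\in\mathcal E).$$

*Proof.* By homogeneity it suffices to treat $\sup|T_{f,H}|\le1$. Then $H$ is $R$-bounded by Lemma 4.2. Choose $n_1\ge n_0$ with $\sum_{j\ge0}\exp(-\theta^{2-2j}n_1)\le\eta/2$.

Starting from $r=R$ and $m=0$, apply Lemma 4.3 repeatedly while $\varepsilon r^2\ge n_1$. The errors sum to at most $\eta/2$, so the bound $|T|\le2$ persists. No choice along the way depends on $H$. If (a) ever occurs, take $h=0$.

Otherwise we stop after $O(\log R)$ steps with a function $f_*$, a number $m_*$ and a linear map $L_*$ such that
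$$|T_{f,H}(0)-T_{f_*,L_*H}([m_*])|\le\eta/2 .$$
There are $R^{O(1)}$ possible pairs $(m_*,L_*)$. Both $f_*$ and $L_*H$ belong to the set $\{g:|g(z)|\le e^{\Lambda(\varepsilon|z|^2+n_1)}\}$, which is compact in $\mathcal F$. By Lemma 3.1(ii) and Cauchy–Schwarz, we may replace $f_*$ by a point $g$ of a fixed finite net of this set, at cost $\eta/2$. Take $h(H)=T_{g,L_*H}([m_*])$. ∎

## 5. Decomposition over a fixed family of states

From now on $\varepsilon$ is fixed, and $c,C$ denote positive absolute constants. Put $\mu=(2+\varepsilon)/4$ and $\varepsilon_1=\varepsilon/100$. For entire $F$, define
$$\|F\|_1=\sup|F|e^{-\varepsilon_1|z|^2},\qquad\|F\|_2=\sup|F|e^{-\varepsilon_1|z|^2/2},$$
$$v_\xi(z)=v^F_\xi(z)=T^{\varepsilon/2}_{F,e_z}(\xi)=F(z+x)\,e^{yz+xy/2-\mu|\xi|^2/2}.$$
We have
$$|v_\xi(z)|\le|F(z+x)|\,e^{|y||z|-\varepsilon|\xi|^2/8}\le\|F\|_1e^{C|z|^2-\varepsilon|\xi|^2/16}.$$
Hence we can fix $\Theta$ so that
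$$\|v_\xi\|_{\mathcal F_\Theta}\le C\|F\|_1e^{-\varepsilon|\xi|^2/16}.\tag{5.1}$$
Let $K_F=\int v_\xi v_\xi^*\,d\xi$, an operator on $\mathcal F_\Theta$.

**Proposition 5.1.** *There are vectors $u_\lambda\in\mathcal F_\Theta$ and numbers $k_\lambda>0$, $\lambda=0,1,\dots$, with $u_0\equiv1$ and $\sum_\lambda k_\lambda u_\lambda u_\lambda^*=I$, such that every $F$ with $0<\|F\|_2<\infty$ has weights $p_\lambda(F)\ge0$ satisfying:*

*(i) $K_F=\sum_\lambda p_\lambda(F)u_\lambda u_\lambda^*$;*

*(ii) $p_\lambda(F)\le C\|F\|_2^2\,k_\lambda$;*

*(iii) $p_0(F)\ge c\|F\|_1^2\,(\|F\|_1/\|F\|_2)^C$;*

*(iv) $\sup_\lambda k_\lambda^{-1}\big|\,p_\lambda(F)/|F(0)|^2-p_\lambda(1)\big|\to0$ as $\|F/F(0)-1\|_2\to0$.*

The proof uses a Neumann series, as in atomic decompositions of Fock spaces [10], and the splitting of a diagonally dominant matrix into $2\times2$ pieces [2].

*Proof.* Say that $F$ has *level* $\ell\in\{1,2,\dots\}$ if $\|F\|_1\le2$ and $\max_{|z|\le\ell}|F|\ge1$. Steps 1–3 treat such $F$. The small absolute constant $\eta$ is fixed in Step 2. Constants in bounds of the form $C\eta$ do not depend on it.

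**Step 1: approximation at lattice points.** For $\nu\in(\eta\mathbb Z[i])^2$ and $H\in\mathcal E$, put
$$\|H\|_\nu=\sup_\xi|T^{\varepsilon/2}_{F,H}(\xi)|\,e^{-\varepsilon|\xi-\nu|^2/8}.$$
Apply Lemma 3.1(iii) with parameter $\varepsilon/2$ and $\xi_0=\nu$. It gives $f=e^{-pz}F(z+u)$ and $\tilde H=\chi(0)^{-1}e^{-qz}H(z+v)$, with
$$T^\varepsilon_{f,\tilde H}(0)=T^{\varepsilon/2}_{F,H}(\nu),\qquad\sup|T^\varepsilon_{f,\tilde H}|=\|H\|_\nu.\tag{5.2}$$
Since $|p|,|u|\le C|\nu|$, we have $f\in\mathcal C_R$ with $R=C(\ell+|\nu|)$.

The function $v_\xi e^{\mu|\xi|^2/2}$ is entire in $\xi$. By (5.1), the reproducing formula applies:
$$v_\xi=\int J(\xi,\xi')v_{\xi'}\,d\xi',\qquad J(\xi,\xi')=(\mu/\pi)^2e^{-\mu|\xi-\xi'|^2/2+i\mu\operatorname{Im}(\xi\cdot\bar\xi')}.\tag{5.3}$$
Suppose a linear functional satisfies $|h(H)|\le t\|H\|_\nu$ on $\mathcal E$. The functions $T^{\varepsilon/2}_{F,H}$ vanish at infinity. By the Hahn–Banach and Riesz theorems, $h(H)$ is the integral of $T^{\varepsilon/2}_{F,H}(\xi)e^{-\varepsilon|\xi-\nu|^2/8}$ against a measure of total variation at most $t$. Taking $H=e_z$ and using (5.3), we get
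$$h(e_z)=\int E(\xi)v_\xi(z)\,d\xi,\qquad|E(\xi)|\le Ct\,e^{-c|\xi-\nu|^2}.\tag{5.4}$$

We use (5.4) three times. First, Theorem 4.4 and (5.2) give
$$v_\nu=h_\nu+\int E_\nu(\xi)v_\xi\,d\xi,\qquad|E_\nu(\xi)|\le C\eta\,e^{-c|\xi-\nu|^2}.\tag{5.5}$$
Here $h_\nu$ belongs to a set $\mathcal U_{\nu,\ell}$ of at most $C(\ell+|\nu|)^C$ functions, which does not depend on $F$. By (5.1) and (5.5), $\|h_\nu\|\le Ce^{-c|\nu|^2}$. We discard the members of $\mathcal U_{\nu,\ell}$ that violate this bound. We also add $v^1_\nu$, the vector $v_\nu$ for $F\equiv1$. Note that $v^1_0=1=:u_0$.

Second, suppose $F(0)=1$ and $t=\|F-1\|_2\le1$, so that $F$ has level one. Lemma 4.2 bounds $\tilde H$, and hence
$$|T^{\varepsilon/2}_{F-1,H}(\nu)|\le C_\nu t\,\|H\|_\nu$$
with $C_\nu$ depending only on $\nu$. Call such an $F$ *nearly constant* if $C_0t\le\eta$. For nearly constant $F$ we choose $h_\nu=v^1_\nu$ whenever $C_\nu t\le\eta$. Then (5.5) holds with $C_\nu t$ in place of $\eta$. In particular $h_0=u_0$, and each $E_\nu$ tends to $0$ as $t\to0$.

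Third, Lemma 4.2 gives $|H(0)|\le e^{C\ell^2}\|H\|_0$. Hence
$$u_0=\int\tilde E(\xi)v_\xi\,d\xi,\qquad|\tilde E(\xi)|\le e^{C\ell^2-c|\xi|^2}.\tag{5.6}$$
With the constant of (5.6), put $\kappa=\eta e^{-2C\ell^2}$. If $F$ is nearly constant, put $\kappa=0$ instead.

**Step 2: removing the error.** Partition $\mathbb C^2$ into cubes of side $\eta$ centred at the lattice points. For $\xi$ in the cube of $\nu$, let $\vartheta(\xi)=\mu\operatorname{Im}(\xi\cdot\bar\nu)$. Then
$$|J(\xi,\xi')-e^{i\vartheta(\xi)}J(\nu,\xi')|\le C\eta\,e^{-c|\xi-\xi'|^2}.$$
Let $w(\xi)=e^{-|\xi|}(1+|\xi|)^{-5}$, so that $w*w\le Cw$. Equations (5.3) and (5.5) yield
$$v_\xi=e^{i\vartheta(\xi)}h_\nu+\int E(\xi,\xi')v_{\xi'}\,d\xi',\qquad|E(\xi,\xi')|\le C\eta\,w(\xi-\xi').$$
For small $\eta$ the Neumann series converges, and the kernel of $(I-E)^{-1}-I$ is bounded by $C\eta\,w(\xi-\xi')$. The kernel $\kappa\tilde E(\xi)\overline{\tilde E(\xi')}$ obeys the same bound.

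Substitute into $K_F-\kappa u_0u_0^*$, using (5.6), and integrate over the cubes. We obtain
$$K_F-\kappa u_0u_0^*=\eta^4\sum_{\nu,\nu'}(\delta_{\nu\nu'}+X_{\nu\nu'})\,h_\nu h_{\nu'}^*,\tag{5.7}$$
where $X$ is Hermitian, $|X_{\nu\nu'}|\le Ce^{-|\nu-\nu'|}$ and $\sum_{\nu'}|X_{\nu\nu'}|\le C\eta$. Fix $\eta$ so that the last sum is at most $\frac14$.

**Step 3: positivity.** For $|\omega|=1$,
$$\bar\omega\,hh'^*+\omega\,h'h^*=(h+\omega h')(h+\omega h')^*-hh^*-h'h'^*.$$
Apply this with $\omega\in\{\pm1,\pm i\}$ to the real and imaginary parts of the off-diagonal entries in (5.7). Then $K_F-\kappa u_0u_0^*$ becomes a sum of rank-one terms of two kinds:

- the vectors $h_\nu$, with weights in $[\eta^4/2,\,2\eta^4]$;
- the vectors $h_\nu+\omega h_{\nu'}$, with weights in $[0,\,Ce^{-|\nu-\nu'|}]$.

Let $\lambda$ range over the labels $(\nu,h)$ and $(\nu,\nu',h,h',\omega)$, where $h\in\mathcal U_{\nu,\ell}$ and $h'\in\mathcal U_{\nu',\ell}$ for some $\ell$. Let $u_\lambda$ be $h$ or $h+\omega h'$ respectively. The label $(0,u_0)$ is called $\lambda=0$, and it also receives the weight $\kappa$. Unused labels get weight zero. We have (i), and $p_0(F)\ge ce^{-C\ell^2}$.

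On the two kinds of labels available at level $\ell$, put $k^{(\ell)}_\lambda=1$ and $k^{(\ell)}_\lambda=e^{-|\nu-\nu'|}$ respectively. Put $k_\lambda^{(\ell)}=0$ otherwise. Then
$$p_\lambda(F)\le Ck^{(\ell)}_\lambda,\qquad\sum_\lambda k^{(\ell)}_\lambda\|u_\lambda\|^2\le C\ell^C .$$
Thus $k'=\sum_\ell e^{-\ell}k^{(\ell)}$ satisfies $\sum_\lambda k'_\lambda\|u_\lambda\|^2<\infty$. Choose $k\ge ck'$ such that $k_\lambda/k'_\lambda\to\infty$ along an enumeration of the labels and $\sum_\lambda k_\lambda\|u_\lambda\|^2\le1$. The positive operator $I-\sum_\lambda k_\lambda u_\lambda u_\lambda^*$ is a countable sum of rank-one operators. Add their vectors as new labels, with $k_\lambda=1$ and $p_\lambda\equiv0$.

**Step 4: general $F$.** If $F/F(0)$ is nearly constant, set $p(F)=|F(0)|^2p(F/F(0))$. Then (i)–(iii) are immediate.

Otherwise set $p(F)=\|F\|_1^2\,p(F/\|F\|_1)$, using the level $\ell=\lfloor|z_1|\rfloor+1$, where $z_1$ attains $\|F\|_1$. Since
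$$e^{\varepsilon_1|z_1|^2/2}\le\|F\|_2/\|F\|_1,$$
we have $e^\ell\|F\|_1^2\le C\|F\|_2^2$ and $e^{-C\ell^2}\ge c(\|F\|_1/\|F\|_2)^{C}$. These give (ii) and (iii).

Finally, let $F(0)=1$ and $\|F-1\|_2\to0$. Each $h_\nu$ eventually equals $v_\nu^1$, and $E$ converges pointwise to its value for $F\equiv1$. By dominated convergence, $p_\lambda(F)\to p_\lambda(1)$ for every $\lambda$. Since $p(F)\le Ck'$ and $k/k'\to\infty$, (iv) follows. ∎

## 6. The local model

### 6.1. Localizing the channel

Put
$$V=\frac{4\mu}{4\mu^2-1},\qquad U=\frac{4\mu^2+1}{4\mu^2-1},\qquad\text{so that}\quad U^2-V^2=1 .$$
Fix $\tau>0$. For a small absolute constant $s_0$, let
$$s=\frac{s_0}{\sqrt{1+\tau}},\qquad a=\frac VU\sqrt\tau\,s,\qquad q=\Theta s^2\le\tfrac12 .$$
Both $s$ and $a$ are at most $s_0$.

Define $S:\mathcal F_\Theta\to\mathcal F$ by $Su(z)=u(sz)$, and let $\psi_\lambda=Su_\lambda$. Then $\psi_0$ is the vacuum, and
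$$\sum_\lambda k_\lambda\psi_\lambda\psi_\lambda^*=SS^*=q^{\hat n}.\tag{6.1}$$
For $\varphi\in\mathcal F$, write $\|\varphi\|_*^2=\langle\varphi|2^{-\hat n}|\varphi\rangle$ and $\varphi_\alpha=D(\sqrt\tau\alpha)^*\varphi$. Cauchy–Schwarz gives
$$|\varphi(w)|\le\|\varphi\|_*e^{|w|^2},\qquad|\varphi(w)-\varphi(0)|\le\sqrt2\,\|\varphi\|_*|w|e^{|w|^2}.\tag{6.2}$$
With $F(z)=\varphi(az)$, set $p_\lambda[\varphi]=p_\lambda(F)$, with $p_\lambda[0]=0$, and
$$\Gamma(\varphi\varphi^*)=SK_FS^*=\sum_\lambda p_\lambda[\varphi]\,\psi_\lambda\psi_\lambda^* .$$
This defines a normal completely positive map, with Kraus operators $\varphi\mapsto Sv^F_\xi$. By (5.1) and (6.2), $\operatorname{tr}\Gamma(\varphi\varphi^*)\le C\|\varphi\|_*^2$. In particular $\Gamma(I)$ is trace class.

**Lemma 6.1.** *Suppose $b_0:=Vs_0^2\le\frac14$. There are $Z>0$ and a channel $\mathcal G_{\tau,N_0}$ with $N_0\le\tau-\frac{b_0}{4U^2}\min(\tau,1)$ such that*
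$$Z\,\mathcal G^*_{\tau,N_0}(\varphi\varphi^*)=\int D(\alpha)\,\Gamma(\varphi_\alpha\varphi_\alpha^*)\,D(\alpha)^*\,d\alpha\qquad(\varphi\in\mathcal F).$$

The proof is a Gaussian computation, given in Appendix C.

**Lemma 6.2.** *There is an absolute $c_0>0$ with the following property. For every $\eta>0$, if $s_0$ is small enough, then for all $\tau$ and $\varphi$:*

*(i) $\big|p_\lambda[\varphi]-|\varphi(0)|^2p_\lambda(1)\big|\le\eta\|\varphi\|_*^2\,k_\lambda$ for all $\lambda$;*

*(ii) if $\|\varphi\|_*\le2|\varphi(0)|$, then $p_0[\varphi_\alpha]\ge c_0|\varphi(0)|^2e^{-|\alpha|^2/(4q)}$ for all $\alpha$.*

*Proof.* (i) By (6.2), $\|F-F(0)\|_2\le Ca\|\varphi\|_*$. If $|\varphi(0)|\ge\sqrt a\,\|\varphi\|_*$, then $\|F/F(0)-1\|_2\le C\sqrt a$, and Proposition 5.1(iv) applies. Otherwise $\|F\|_2\le C\sqrt a\,\|\varphi\|_*$, and both terms are at most $Ca\|\varphi\|_*^2k_\lambda$ by Proposition 5.1(ii).

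(ii) Assume $|\varphi(0)|=1$, and put $\beta=\sqrt\tau\alpha$. Then $\varphi_\alpha(w)=e^{-|\beta|^2/2-\beta w}\varphi(w+\bar\beta)$. Consequently
$$|\varphi_\alpha(w)|\le2e^{3|w|^2+3|\beta|^2},\qquad|\varphi_\alpha(-\bar\beta)|\ge1 .$$
For $0<\gamma<1$, Hadamard's three-circles theorem with radii $\gamma|\beta|$, $|\beta|$, $2|\beta|$ gives
$$\max_{|w|\le\gamma|\beta|}|\varphi_\alpha|\ge e^{-C_\gamma(1+|\beta|^2)}.$$
This is also true for $\beta=0$. Hence $F(z)=\varphi_\alpha(az)$ satisfies
$$\|F\|_1\ge e^{-C_\gamma(1+|\beta|^2)-\varepsilon_1\gamma^2|\beta|^2/a^2},\qquad\|F\|_2\le2e^{3|\beta|^2}.$$
Now $|\beta|^2/a^2=(\Theta U^2/V^2)\,|\alpha|^2/q$. By Proposition 5.1(iii),
$$p_0[\varphi_\alpha]\ge\exp\big(-C'_\gamma-(C'_\gamma a^2+C\gamma^2)\,|\alpha|^2/q\big).$$
Choose $\gamma$ with $C\gamma^2\le\frac18$, and then $s_0$ with $C_\gamma's_0^2\le\frac18$. ∎

### 6.2. The parent measurement

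**Theorem 6.3.** *There is $\delta\in(0,1)$ such that $\mathcal G_{\tau,N}$ is incompatibility breaking for every $\tau>0$ and every $N\ge\tau-\delta\min(\tau,1)$.*

*Proof.* Fix $s_0$ so that Lemma 6.1 applies and Lemma 6.2 holds with $\eta=c_0/32$. Let $\delta=b_0/(4U^2)$. Since $\mathcal G_{\tau,N}=\mathcal G_{1,N-N_0}\circ\mathcal G_{\tau,N_0}$, it suffices to treat $N=N_0$.

First let the POVM be $(\varphi_j\varphi_j^*)_j$, with countably many outcomes. We use only three properties of the nonnegative weights $p[\varphi_{j,\alpha}]$: Proposition 5.1(i), Proposition 5.1(iii) and Lemma 6.2(i). These are Borel conditions on $(\alpha,p)$. By the Jankov–von Neumann theorem [11, Theorem 18.1], a Borel relation with nonempty sections has a Lebesgue measurable selection. We may therefore take the weights measurable in $\alpha$.

For every $\alpha$,
$$\sum_j|\varphi_{j,\alpha}(0)|^2=1,\qquad\sum_j\|\varphi_{j,\alpha}\|_*^2=\operatorname{tr}2^{-\hat n}=2.\tag{6.3}$$
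Call $j$ *good at* $\alpha$ if $\|\varphi_{j,\alpha}\|_*\le2|\varphi_{j,\alpha}(0)|$. By (6.3), the good indices carry at least half of the first sum. Normalizing their terms gives a probability vector $(t_j(\alpha))_j$, supported on the good indices, with
$$t_j(\alpha)\le2|\varphi_{j,\alpha}(0)|^2 .$$

Let $\bar p_\lambda$ be the sum of $p_\lambda[\varphi]$ over the photon-number basis. By Lemma 6.2(i) and (6.3), both $\bar p_\lambda$ and $\sum_jp_\lambda[\varphi_{j,\alpha}]$ are within $2\eta k_\lambda$ of $p_\lambda(1)$. Therefore
$$r_\lambda(\alpha):=\bar p_\lambda+4\eta k_\lambda-\sum_jp_\lambda[\varphi_{j,\alpha}]\ge0 .$$
Both of these weight sequences decompose $\Gamma(I)$. So (6.1) gives
$$\sum_\lambda r_\lambda(\alpha)\,\psi_\lambda\psi_\lambda^*=4\eta\,q^{\hat n}.\tag{6.4}$$
Define
$$P_j(\alpha,\lambda)=p_\lambda[\varphi_{j,\alpha}]+t_j(\alpha)\,r_\lambda(\alpha)-4\eta\,\mathbf 1_{\{\lambda=0\}}\,(t_j*\varrho_q)(\alpha).$$
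We check three properties.

*Positivity.* Up to a phase, $\varphi_{j,\alpha}=(\varphi_{j,\alpha'})_{\alpha-\alpha'}$. Lemma 6.2(ii) thus gives, for all $\alpha'$,
$$t_j(\alpha')\le\frac2{c_0}\,p_0[\varphi_{j,\alpha}]\,e^{|\alpha-\alpha'|^2/(4q)}.$$
Since $q\le\frac12$, we have $\int\varrho_q(\alpha)e^{|\alpha|^2/(4q)}d\alpha\le4$. Hence $4\eta\,(t_j*\varrho_q)(\alpha)\le p_0[\varphi_{j,\alpha}]$, and $P_j\ge0$.

*The correct effects.* Write $\Pi_{\alpha,\lambda}=D(\alpha)\psi_\lambda\psi_\lambda^*D(\alpha)^*$. By (6.4) and (3.2), the last two terms of $P_j$ cancel when integrated against $\Pi_{\alpha,\lambda}$. Lemma 6.1 gives
$$\int\sum_\lambda P_j(\alpha,\lambda)\,\Pi_{\alpha,\lambda}\,d\alpha=Z\,\mathcal G^*_{\tau,N_0}(\varphi_j\varphi_j^*).\tag{6.5}$$

*A common total.* We have
$$\sum_jP_j(\alpha,\lambda)=\bar p_\lambda+4\eta k_\lambda-\frac{4\eta}{1-q}\mathbf 1_{\{\lambda=0\}}=:\omega_\lambda ,$$
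which does not depend on the POVM.

Summing (6.5) over $j$ shows that
$$G(d\alpha,\lambda)=Z^{-1}\omega_\lambda\Pi_{\alpha,\lambda}\,d\alpha$$
is a POVM. The responses $P_j/\omega_\lambda$, defined where $\omega_\lambda>0$, satisfy (1.2).

Every effect is a countable sum of rank-one effects, so the same $G$ serves all discrete POVMs. For a general POVM, embed its outcome space in $[0,1]$ and discretize with mesh tending to zero. The response kernels are positive unital maps $C[0,1]\to L^\infty(G)$. By separability and weak-$*$ compactness, a subsequence converges weak-$*$ on every continuous function. The limit is given by a Markov kernel, and it satisfies (1.2). ∎

### 6.3. Gaussian states

**Corollary 6.4.** *Let $\tau-\delta\min(\tau,1)\le N<\tau$. Apply $\mathcal G_{\tau,N}$ to the first mode of a two-mode squeezed vacuum with $\bar n>0$ photons per mode. The resulting Gaussian state is entangled and has an LHS model for all POVMs on the first mode. In particular, it violates no Bell inequality.*

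*Proof.* The model comes from Theorem 6.3. The annihilation operators satisfy
$$\langle a_1^\dagger a_1\rangle=\tau\bar n+N,\qquad\langle a_2^\dagger a_2\rangle=\bar n,\qquad|\langle a_1a_2\rangle|^2=\tau\bar n(\bar n+1).$$
By Cauchy–Schwarz, separable states obey $|\langle a_1a_2\rangle|^2\le\langle a_1^\dagger a_1\rangle\langle a_2^\dagger a_2\rangle$. This fails when $N<\tau$. ∎

Let $\Omega$ be the one-mode symplectic form, and normalize the vacuum covariance to $I$. A two-mode Gaussian state with covariance $\Sigma$ is faithful when $\Sigma+i(\Omega\oplus\Omega)>0$.

**Corollary 6.5.** *The covariance matrix of every faithful separable two-mode Gaussian state has a neighbourhood in which all Gaussian states are unsteerable in both directions, for all POVMs. Hence the entangled Gaussian states with this property contain a nonempty open set.*

*Proof.* Let $\Sigma=\begin{pmatrix}\Sigma_1&K\\K^T&\Sigma_2\end{pmatrix}$ be faithful. Take a two-mode Gaussian purification of the second mode, with blocks $\Sigma_0,K_0,\Sigma_2$. Then $K_0$ is invertible, and purity gives $\Sigma_0+i\Omega=K_0(\Sigma_2+i\Omega)^{-1}K_0^T$.

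Put $X=KK_0^{-1}$, $Y=\Sigma_1-X\Sigma_0X^T$ and $\tau=\det X$. Then
$$Y+i(1-\tau)\Omega=\Sigma_1+i\Omega-K(\Sigma_2+i\Omega)^{-1}K^T>0 .$$
So $(X,Y)$ is a Gaussian channel [19], and it produces $\Sigma$ from the purification. The same formula shows that $\tau$ and $Y$ are continuous in $\Sigma$, and that $\sqrt{\det Y}>|1-\tau|$.

For two modes, separability is equivalent to positivity of the partial transpose [18]. Here that condition reads $\sqrt{\det Y}\ge|1+\tau|$. If the inequality is strict, all nearby states are separable.

If it is an equality, then $\tau>0$. Whenever $\tau>0$, Gaussian unitaries at the input and output reduce $(X,Y)$ to $(\sqrt\tau I,\sqrt{\det Y}\,I)$. This is $\mathcal G_{\tau,N}$ with $2N=\tau+\sqrt{\det Y}-1$. At $\Sigma$ we have $N=\tau$, so (2.1) holds nearby.

Exchanging the modes gives the other direction. For the last assertion, take a faithful state on the separability boundary. ∎

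## 7. Conclusions and future directions

Entanglement of a Gaussian state implies neither steering nor Bell nonlocality, even when all measurements on a single copy are allowed. Several questions remain.

First, we have not determined the exact incompatibility-breaking threshold. The proof gives a very small $\delta$, which we have not computed. Gaussian measurements show that $\delta\le\frac12$.

Second, the model concerns one round of measurements on one copy. It does not address local filtering by the measuring party, or joint measurements on several copies.

Finally, Lemma 4.3 relies on the zeros of functions of one variable. Extending Corollary 6.5 to several modes per party requires a substitute in several variables.

## Appendix A. Proofs of Section 3

*Proof of Lemma 3.1.* By the reproducing formula of $\mathcal F_{1/5}$, each function in $\mathcal S$ is an integral of exponentials $e_a$ against a density that is $O(e^{-5|a|^2/2})$. By Fubini's theorem it suffices to check the bilinear identities for $f=e_a$ and $H=e_b$. In that case $\Phi_{f,H}=e^{ax+by+ab}$.

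Part (i) follows from $\mathbb E\,e^{a\zeta-b\bar\zeta}=e^{-ab}$. The same Gaussian integral gives
$$\Phi_{f,H}(x,y)=\frac1\pi\int_{\mathbb C}f(w)H(\bar w)\,e^{-(w-x)(\bar w-y)}\,dw .$$
At $(x,y)=[m]$ the exponential has modulus $e^{|m|^2-|w|^2}$, while $W([m])\ge|m|^2$. This proves (ii).

For (iii), substitution gives $\Phi_{f_1,H_1}(\xi)=e^{pq-px-qy}\,\Phi_{f,H}(\xi+\xi_0)$. Expanding the squares in $W$ gives
$$W(\xi+\xi_0)=W(\xi)+W(\xi_0)+\operatorname{Re}(px+qy).$$
Together these prove (iii).

For (iv), a real Gaussian integral gives
$$R_Ae_a=\exp\big(-Az^2/2+\sigma az-\bar Aa^2/2\big).$$
Now use
$$\mathbb E\,e^{-A\zeta^2/2+\bar A\bar\zeta^2/2+u\zeta+v\bar\zeta}=\sigma^{-1}\exp\frac{uv+\bar Au^2/2-Av^2/2}{\sigma^2}$$
with $u=\sigma a-Ax$ and $v=\sigma b+\bar Ay$. Writing $(x',y')=U_A\xi$, we find
$$\Phi_{R_Ae_a,R_{-\bar A}e_b}(\xi)=\sigma^{-1}\exp\Big(ax'+by'+ab+\frac{\bar Ay^2-Ax^2-2|A|^2xy}{2\sigma^2}\Big).$$
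The last fraction equals $(x'y'-xy)/2$, and $|U_A\xi|=|\xi|$. ∎

## Appendix B. Proofs of Section 4

*Proof of Lemma 4.3.* Put $n=\varepsilon r^2$. Suppose (a) fails for some $H_0\in\mathcal H_r(f)$, and let $G=fH_0^\sharp$. By (4.1),
$$e^{-n'}<2e^{4\Lambda\varepsilon|m|^2+2\Lambda n-|m|^2},\qquad\text{so}\quad|m|=O(\sqrt\varepsilon\,r).$$
Lemma 3.1(ii) gives $\mathbb E|G(\zeta)|>e^{-n'}$. The event $|\zeta|>r'$ contributes at most $2e^{2\Lambda n-r'^2/2}\le\frac12e^{-n'}$. So there is $z_0$ with $|z_0|\le r'$ and $|G(z_0)|\ge e^{-2n'}$. Since $H_0$ is $r$-bounded, $|f(z_0)|\ge e^{-3\Lambda n}$.

**Step 1: counting zeros.** Let $z_j$ be the zeros of $f(z_0+\cdot)$, with multiplicity. Jensen's formula for $G$ and Lemma 4.1 give
$$\sum_{|z_j|<t}\log\frac t{|z_j|}\le7\varepsilon t^2\qquad(r'\le t\le r/4).\tag{B.1}$$
Hence at most $C\varepsilon t^2$ zeros have modulus below $t$, for $r'\le t\le r/8$.

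Call $z_j$ *near* if $|z_j|<200r'$, and *far* if $200r'\le|z_j|<r/8$. By (B.1) with $t=400r'$, and by summation over dyadic annuli,
$$\sum_{\rm near}\log\Big(1+\frac{100r'}{|z_j|}\Big)\le Cn',\qquad\sum_{\rm far}\frac{r'^3}{|z_j|^3}\le Cn'.\tag{B.2}$$
Likewise $\sum_{\rm far}|z_j|^{-1}=O(\varepsilon r)$ and $\sum_{\rm far}|z_j|^{-2}=O(\varepsilon)$.

**Step 2: extracting a Gaussian factor.** On $|z|<r/8$, write
$$f(z_0+z)=f(z_0)\,e^{\phi(z)}\prod_{|z_j|<r/8}(1-z/z_j),\qquad\phi(z)=\sum_{k\ge1}\phi_kz^k .$$
The product has modulus at least one on $|z|=r/4$. The maximum principle therefore gives $\operatorname{Re}\phi\le5\Lambda n$. By the Borel–Carathéodory inequality, $|\phi_k|\le10\Lambda n(8/r)^k$. On $|z|\le100r'$, the terms with $k\ge3$ sum to at most $C\Lambda\theta n'\le n'$, by the choice of $\theta$.

Expand $\log(1-z/z_j)$ to second order for the far zeros, and set
$$Q(z_0+z)=\log|f(z_0)|+\Big(\phi_1-\sum_{\rm far}\frac1{z_j}\Big)z+\Big(\phi_2-\sum_{\rm far}\frac1{2z_j^2}\Big)z^2 .$$
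By (B.2),
$$|fe^{-Q}|\le e^{Cn'}\ \text{ on }|z|\le98r',\qquad|fe^{-Q}|(z_0)\ge e^{-Cn'}.\tag{B.3}$$
Write $Q(z)=l+pz+Az^2/2$. Then $l=O(\varepsilon r^2)$, $p=O(\varepsilon r)$ and $A=O(\varepsilon)$.

Round $l,p,A$ to the lattices $n'\mathbb Z[i]$, $\varepsilon r'\mathbb Z[i]$ and $\varepsilon\mathbb Z[i]$. This preserves (B.3) with a larger absolute $C$, and it leaves $O(1)$ possibilities for $Q$.

For every $H\in\mathcal H_r(f)$, Lemma 4.1 gives $|fH^\sharp|\le e^{Cn'}$ on $|z|\le98r'$. Lemma 3.2 and (B.3) now imply
$$|He^{Q^\sharp}|\le e^{Cn'}\quad\text{on }|z|\le49r'.\tag{B.4}$$

**Step 3: removing the factor.** Choose $x_0,m'\in\mathbb C$ so that
$$U_A[m']+\xi_0=[m],\qquad\xi_0=(x_0,y_0),\quad y_0=(1+\varepsilon)\bar x_0-2p .$$
The real-linear part of this system is within $O(\varepsilon)$ of the invertible map $(x_0,m')\mapsto(x_0+m',\bar x_0-\bar m')$. So the solution is unique, and $|x_0|+|m'|=O(\sqrt\varepsilon\,r)$.

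For this $\xi_0$, the number $p$ of Lemma 3.1(iii) is our $p$. The other quantities there satisfy
$$|u|+|v|=O(\sqrt\varepsilon\,r),\qquad q+\bar p=\tfrac\varepsilon2(x_0+\bar y_0)=O(\varepsilon^{3/2}r),\qquad\log|\chi|=O(\varepsilon^2r^2).\tag{B.5}$$
The last estimate uses $x_0-\bar y_0=2\bar p-\varepsilon x_0$.

With $f_1,H_1$ as in that lemma, define
$$\tilde f=R_A(e^{-l}f_1),\qquad\tilde H=\sigma\,\chi(U_A[m'])^{-1}R_{-\bar A}(e^lH_1).$$
We first bound these functions. The integrands in (3.3) have moduli
$$|e^{-Q(w)}f(w+u)|\qquad\text{and}\qquad|e^{Q^\sharp(w)-(q+\bar p)w}H(w+v)|.$$
For $|w|\le48r'$, (B.5) shows that $Q(w+u)-Q(w)$, $Q^\sharp(w+v)-Q^\sharp(w)$ and $(q+\bar p)w$ are all $O(\varepsilon^{3/2}r^2)$. This is at most $n'$ for small $\varepsilon$. By (B.3) and (B.4), both integrands are at most $e^{Cn'}$ there. For all $w$ they are at most $e^{O(\varepsilon)(|w|^2+r^2)}$.

If $|z|\le32r'$, then $|w|>48r'$ forces $|A|Z^2\ge256r'^2$ in (3.3). Since $A=O(\varepsilon)$, this event contributes at most $1$. Therefore
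$$|\tilde f|,|\tilde H|\le e^{C_1n'}\ \text{ on }|z|\le32r',\qquad|\tilde f|,|\tilde H|\le e^{O(\varepsilon)(|z|^2+r^2)}\ \text{ on }\mathbb C,\tag{B.6}$$
where $C_1$ does not depend on $\Lambda$ or $\theta$. In particular $\tilde f,\tilde H\in\mathcal S$. Lemma 3.1(iii) and (iv) give the exact identities
$$|T_{\tilde f,\tilde H}(\xi)|=|T_{f,H}(U_A\xi+\xi_0)|,\qquad T_{\tilde f,\tilde H}([m'])=T_{f,H}([m]).\tag{B.7}$$

**Step 4: truncation.** Let $f'$ and $LH$ be the Taylor polynomials of $\tilde f$ and $\tilde H$ of degree $d=\lceil(2C_1+2)n'\rceil$. By Cauchy's estimates, both are bounded by
$$2e^{C_1n'}\max\big(1,|z|/(16r')\big)^d\le2e^{C_1n'+d|z|^2/r'^2}.$$
They are therefore $r'$-bounded if $\Lambda=\max(180,\,2C_1+3)$. This fixes $\Lambda$.

On $|z|\le2r'$, the truncation errors are at most $e^{C_1n'}16^{-d}$. For $|\xi|\le r'$, split the expectation defining $\Phi$ at $|\zeta|=r'$ and use (B.6). We obtain
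$$|T_{f',LH}(\xi)-T_{\tilde f,\tilde H}(\xi)|\le3e^{2C_1n'}16^{-d}+e^{O(\varepsilon r^2)-r'^2/2}\le e^{-n'}.$$
The ball $|\xi|\le r'$ contains $[m']$, and $\xi\mapsto U_A\xi+\xi_0$ maps it into the ball of radius $r$. So (B.7) gives both inequalities in (b). Finally, $(m',L)$ is determined by $r$, $m$ and the rounded polynomial $Q$, so the list has $O(1)$ members. ∎

## Appendix C. Proofs of Section 6

*Proof of Lemma 6.1.* Since $\operatorname{tr}\Gamma(\varphi\varphi^*)\le C\|\varphi\|_*^2$ and $\int\|\varphi_\alpha\|_*^2\,d\alpha=2\pi\|\varphi\|^2/\tau$, the right-hand side is a bounded operator-valued quadratic form in $\varphi$. It is enough to compare the two sides for $\varphi=|w\rangle$, in the coherent state $|\beta\rangle$.

Put $P=aw$ and $Q=s\bar\beta$. Then
$$\langle\beta|\Gamma(|w\rangle\langle w|)|\beta\rangle=e^{-|w|^2-|\beta|^2}\int e^{2\operatorname{Re}(PQ+Px+Qy)+\operatorname{Re}xy-\mu|\xi|^2}\,d\xi .$$
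Integrating in $y$ and then in $x$, the integral is a constant multiple of
$$\exp\big(V|P|^2+V|Q|^2+2U\operatorname{Re}PQ\big).$$
Let $b=Vs^2=b_0/(1+\tau)$ and $b'=Va^2=\tau b(1-U^{-2})$. Since $Uas=\sqrt\tau\,b$, the expectation is proportional to
$$\exp\big(-(1-b')|w|^2-(1-b)|\beta|^2+2\sqrt\tau\,b\operatorname{Re}w\bar\beta\big).$$
This is a Gaussian density in $(w,\beta)$, up to normalization. Its precision matrix has determinant
$$\Delta=(1-b')(1-b)-\tau b^2\in[\tfrac12,1].$$
Replacing $(w,\beta)$ by $(w-\sqrt\tau\alpha,\ \beta-\alpha)$ and integrating in $\alpha$ gives the density of $w-\sqrt\tau\beta$. Up to a constant factor, this is (3.1) with
$$1+N_0=\frac{(1-b)-2\tau b+\tau(1-b')}\Delta .$$
Equivalently,
$$\tau-N_0=\frac{\tau b\,(1-b_0)}{U^2\Delta}.$$
The right-hand side lies between $\frac{b_0}{4U^2}\min(\tau,1)$ and $\min(\tau,1)$. The upper bound shows that $\mathcal G_{\tau,N_0}$ is a channel, and the lower bound is the claimed estimate. ∎
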